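# Exact generation of random bistochastic matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Dirichlet measures on the Birkhoff polytope of bistochastic matrices of order $N$. Their densities are proportional to $\prod_{ij}B_{ij}^{s-1}$, and $s=1$ gives the uniform measure. Cappellini, Sommers, Bruzda and Życzkowski found an ensemble of stochastic matrices whose Sinkhorn limit is locally flat at the center of the polytope. For every $N$ we construct an ensemble whose Sinkhorn limit is exactly uniform on the whole polytope, and we do the same for every normalizable Dirichlet measure. For each fixed $s$, including the non-log-concave range $s<1$, an exact sample costs $O(N^2)$ expected operations, which is optimal. For $N\ge3$ we prove that no ensemble with independent columns has such a limit. The construction also gives explicit bounds on the volume of the polytope that differ by a bounded factor.

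## 1 Introduction

A non-negative square matrix is *stochastic* if its columns sum to one, and *bistochastic* if its rows do as well. The bistochastic matrices of order $N\ge2$ form the *Birkhoff polytope* $\mathcal B_N$. We write $dB$ for Lebesgue measure in the $(N-1)^2$ upper left entries, and $\nu(\mathcal B_N)$ for the corresponding volume. Conditioning independent Dirichlet columns on unit row sums leads to the measures

$$\pi_s(dB)\ \propto\ \prod_{i,j}B_{ij}^{\,s-1}\,dB .\tag{1}$$

We shall see that $\pi_s$ is normalizable exactly when $Ns>1$.

Sinkhorn [1] proved that a positive matrix $M$ has a unique bistochastic rescaling $B=D_1MD_2$ by positive diagonal matrices. The factors are unique up to a scalar, and alternating normalization of rows and columns converges to $B$. Cappellini, Sommers, Bruzda and Życzkowski [2] derived an integral formula for the law of $B$ when $M$ is random. For $N=2$ they found an initial ensemble with uniform output. For general $N$ they made the output flat to second order at the center, and showed that Dirichlet columns cannot remove the third order. Their density at the center gave a heuristic estimate of the volume, whose asymptotics is due to Canfield and McKay [3].

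Chatterjee, Diaconis and Sly [4] studied $\pi_1$ and asked for the running time of a Gibbs sampler for it. The fastest general polytope sampler known to us, by Gu, Shi, Tian and Yang [5], is approximate. On $\mathcal B_N$ its bound is $\widetilde O(N^{2\omega+2})$ operations, where $\omega\ge2$ is the matrix multiplication exponent. For *integer* tables, exact sampling is known in linear time for sparse margins [6] and in polynomial time for all margins [7]. Sinkhorn scaling of random matrices has also been used for counting [8], and its concentration is studied in [9, 10]. For $s<1$ the density (1) is unbounded and not log-concave, and we know of no earlier polynomial-time sampler, even an approximate one.

Our aim is to generate $\pi_s$ exactly, in expected time proportional to the number of entries. The obstacle is the Jacobian found in [2], which vanishes at decomposable matrices. We bound its reciprocal by a product of short sums of monomials, one sum for each row. Each monomial can be absorbed into the Dirichlet parameters of the input, and a rejection step then makes the output exact.

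Section 2 states the algorithm and the main theorem. Section 3 computes the law of the output, and Section 4 shows that independent columns cannot produce it. Section 5 treats the acceptance rate and the volume. The convergence estimates are in Appendix A, and the running time is established in Appendices B and C.

## 2 How to generate a bistochastic matrix with a prescribed law?

### 2.1 Notation and weights

Fix $s>0$ and assume $\sigma:=Ns>1$. Constants in $O(\cdot)$ may depend on $s$, but not on $N$. We denote by $\mathbf 1$ the all-ones vector, by $J=\mathbf 1\mathbf 1^\top/N$ the center of $\mathcal B_N$, by $B_i$ the $i$-th row of $B$, and by $\|\cdot\|$ the Euclidean or operator norm. Monomials are written $b^k=\prod_jb_j^{k_j}$ and $B^K=\prod_{ij}B_{ij}^{K_{ij}}$. Put

$$D(B)=\det\big[(I-BB^\top)|_{\mathbf 1^\perp}\big],\qquad G(b)=N\prod_jb_j^{1/N}.\tag{2}$$

For a probability vector $b$ we have $G(b)\le1$.

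Let $b$ have the Dirichlet law with all parameters $s$. Writing $|k|=\sum_jk_j$, its moments are

$$I_k=\mathbb E\,b^k=\frac{\Gamma(\sigma)}{\Gamma(\sigma+|k|)}\prod_j\frac{\Gamma(s+k_j)}{\Gamma(s)} .$$

Stirling's formula, with its decreasing remainder, gives $\Gamma(2q)/\Gamma(q)\le2^{-1/2}(4q/e)^q$. Taking $q=\sigma/2$ we get

$$\mathbb E\,G(b)^{-\sigma/2}\le2^{-1/2}\,\theta_s^{-\sigma/2},\qquad \theta_s:=\frac{e}{2s}\Big(\frac{\Gamma(s)}{\Gamma(s/2)}\Big)^{2/s}.\tag{3}$$

In particular $\theta_s<1$. Fix constants, depending only on $s$, such that

$$0<\theta<\theta_s,\qquad \kappa\ge\kappa_0:=\frac{\log\theta^{-2}}{1-\theta^2}.$$

For $s=1$ we have $\theta_1=e/2\pi$, and we take $\theta=1/3$ and $\kappa=5/2$.

For $\sigma\ge4$ define

$$w(b)=e^{-\kappa/N}\Big[1+\kappa\sum_jb_j^2+(e^\kappa-1-\kappa)\sum_jb_j^3+\frac{4e^\kappa}{\sigma}\Big(\frac{\theta}{G(b)}\Big)^{\sigma/2}\Big].\tag{4}$$

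For the finitely many $N$ with $1<\sigma<4$, define $w(b)=1/G(b)$.

In both cases $w(b)=\sum_kc_kb^k$ with $c_k>0$. In (4) the exponents are $0$, $2\mathbf e_j$, $3\mathbf e_j$ and $-\frac s2\mathbf 1$. In the second case the only exponent is $-\frac1N\mathbf 1$. Thus $s+k_j>0$ always. Finally set

$$W(B)=\prod_iw(B_i),\qquad \beta_k=\exp\frac{(N-1)\max(|k|,0)}{2N(\sigma-1)},\qquad Z=\sum_kc_k\beta_kI_k,\qquad h(x)=\frac{\Gamma(Nx)}{N^{Nx}\,\Gamma(x)^N}.$$

### 2.2 The algorithm

> **Algorithm 1 (Dirichlet columns with random parameters)**
>
> 1) Draw exponents $k^1,\dots,k^N$ independently, choosing $k$ with probability $c_k\beta_kI_k/Z$. Put $s_{ij}=s+k^i_j$. Let $R_i$, $C_j$ and $\Sigma$ be the row sums, column sums and total of $(s_{ij})$.
>
> 2) Draw independent gamma variables $X_{ij}$ of shape $s_{ij}$ and rate one. Normalize the columns of $X$ to obtain a stochastic matrix $M$.
>
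> 3) Let $B$ be the Sinkhorn limit of $M$. Write $M_{ij}=a_iB_{ij}/y_j$, where $a$ and $y=B^\top a$ are probability vectors.
>
> 4) Accept with probability $A_1A_2$, where
> $$A_1=\frac{\Gamma(\Sigma)}{h(\sigma)\prod_i\beta_{k^i}}\prod_j\frac{y_j^{C_j}}{\Gamma(C_j)},\qquad A_2=\frac1{W(B)\,D(B)} .$$
> Otherwise return to step 1).

We count cost in the real arithmetic model. Arithmetic operations, comparisons, integer parts, evaluations of $\exp$, $\log$ and $\Gamma$, and draws of a uniform variable each cost one unit. Gamma variables then have bounded expected cost [11]. For $s=1$ and $N\ge4$, the function $\Gamma$ is needed only at integers and half-integers.

**Theorem 1.** *Let $s>0$ and $Ns>1$.*

1. *We have $A_1,A_2\le1$. The Sinkhorn limit of the accepted matrix $M$ has exactly the law $\pi_s$.*
2. *The acceptance probability is bounded below by a positive constant depending only on $s$. For $s=1$ it exceeds $1/25$ when $N\ge100$, and it tends to $e^{-2}$.*
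3. *A matrix with exactly the law $\pi_s$ can be written down in an expected number $O(N^2)$ of operations.*

Part 3 does not assume that the Sinkhorn limit is available. Every decision is made from finitely many certified approximations to it.

## 3 Probability measures induced by the algorithm

### 3.1 Joint density of the limit and the scaling vector

The following is the change of variables of [2], for general Dirichlet parameters and in the normalization that we need.

**Lemma 2.** *For any positive parameters $s_{ij}$, the pair $(B,a)$ of step 3) has density*

$$\frac{D(B)}N\ \prod_{i,j}\frac{B_{ij}^{\,s_{ij}-1}}{\Gamma(s_{ij})}\ \prod_ia_i^{R_i-1}\ \prod_j\frac{\Gamma(C_j)}{y_j^{C_j}}\tag{5}$$

*with respect to $dB\,da_1\cdots da_{N-1}$.*

*Proof.* By Sinkhorn's theorem, $X_{ij}=e^{u_i+v_j}B_{ij}$ with $u_N=0$ parametrizes the positive matrices bijectively. As unimodular coordinates for $X$, take its upper left block, its first $N-1$ row sums and its $N$ column sums.

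At $u=v=0$, varying $B$ leaves these sums fixed. The Jacobian there is therefore

$$\det\begin{pmatrix}I_{N-1}&B'\\ B'^\top&I_N\end{pmatrix}=\det(I_{N-1}-B'B'^\top)=\frac{D(B)}N,\tag{6}$$

where $B'$ consists of the first $N-1$ rows of $B$. The last equality holds because $I-BB^\top$ is symmetric with zero row sums. At a general point the Jacobian acquires the factor $\prod_{ij}e^{u_i+v_j}$.

Now write $e^{u_i+v_j}=a_ib_j$ with $\sum_i a_i=1$, so that $du\,dv=da\,db/(\prod_i a_i\prod_j b_j)$. Since $\sum_{ij}X_{ij}=\sum_jb_jy_j$, integrating the gamma density over $b$ gives (5). ∎

Changing the sign of the off-diagonal blocks in (6) gives a reduced graph Laplacian. The matrix-tree theorem therefore yields

$$D(B)=N\sum_{\mathcal T}\prod_{(i,j)\in\mathcal T}B_{ij},\tag{7}$$

where $\mathcal T$ runs over the spanning trees of $K_{N,N}$. The same determinant appears in the Jeffreys prior of Guillotte and Perron [12].

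### 3.2 A lower bound for the Jacobian

**Lemma 3.** *Every positive bistochastic matrix satisfies*

$$D(B)\ge\prod_iG(B_i),\tag{8}$$

$$\frac1{D(B)}\le e^{-\kappa}\prod_i\Big[e^{\kappa\|B_i\|^2}\max\Big(1,\frac\theta{G(B_i)}\Big)^2\Big].\tag{9}$$

*If $G(B_i)\ge\theta$ for all $i$, then $\|B-J\|^2\le1-\theta^2$. In all cases $W(B)D(B)\ge1$.*

*Proof.* For a positive vector $g$, let $\mathcal L(g)$ be the Laplacian of the complete graph with edge weights $g_ig_l$. By the weighted Cayley formula, its determinant on $\mathbf 1^\perp$ is

$$N\Big(\sum_ig_i\Big)^{N-2}\prod_ig_i.\tag{10}$$

The matrix $\mathcal L=I-BB^\top$ is the sum of the matrices $\mathcal L(g)$ over the columns $g$ of $B$. Minkowski's determinant inequality and the arithmetic–geometric mean inequality give

$$D^{1/(N-1)}\ge\sum_j\Big(N\prod_iB_{ij}\Big)^{1/(N-1)}\ge N\Big(N\prod_{i,j}B_{ij}^{1/N}\Big)^{1/(N-1)},$$

which is (8).

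Next, $\mathcal L$ is the Laplacian with edge weights

$$(BB^\top)_{il}=\sum_jB_{ij}B_{lj}\ge\frac{G(B_i)\,G(B_l)}N .$$

Put $g_i=\min(1,G(B_i)/\theta)$. Comparing edge weights, we obtain

$$\mathcal L\succeq\theta^2\mathcal L(g)/N,\qquad \mathcal L(g)/N\preceq I-J.$$

If all $g_i=1$, the first relation reads $\mathcal L\succeq\theta^2(I-J)$, which is the stated norm bound.

In general, let $\lambda_l$ and $\mu_l$ be the ordered eigenvalues of $\mathcal L$ and $\mathcal L(g)/N$ on $\mathbf 1^\perp$. Then $\lambda_l\ge\theta^2\mu_l$ and $\mu_l\le1$. By (10),

$$\prod_l\max\Big(1,\frac{\theta^2}{\lambda_l}\Big)\le\prod_l\frac1{\mu_l}=\bar g^{\,2-N}\prod_ig_i^{-1}\le\prod_ig_i^{-2},$$

where the mean $\bar g\le1$ satisfies $\bar g^N\ge\prod_i g_i$.

For $0<\lambda\le1$ we have

$$\lambda^{-1}\le e^{\kappa(1-\lambda)}\max(1,\theta^2/\lambda).$$

On $[\theta^2,1]$ this follows from convexity of $-\log$. Below $\theta^2$ it follows from $e^{\kappa(1-\lambda)}\ge\theta^{-2}$. Multiplying over $l$ and using $\sum_l(1-\lambda_l)=\sum_i\|B_i\|^2-1$ proves (9).

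For $\sigma<4$, the inequality $WD\ge1$ is (8). For $\sigma\ge4$, take a row $b$ and put $x=\|b\|^2\le1$ and $z=(\theta/G(b))^2$. Then

$$e^{\kappa x}\max(1,z)\le1+\kappa x+(e^\kappa-1-\kappa)x^2+e^\kappa\max(z-1,0).$$

Here $x^2\le\sum_jb_j^3$ by the Cauchy–Schwarz inequality, and $z-1\le\frac4\sigma z^{\sigma/4}$ by Bernoulli's inequality. Comparing (9) with (4) finishes the proof. ∎

### 3.3 The law of the accepted matrix

Lemma 3 gives $A_2\le1$. To bound $A_1$, note that $\prod_j y_j^{C_j}$ is largest at $y_j=C_j/\Sigma$. Moreover $x\log x-\log\Gamma(x)$ is concave, because the digamma function satisfies $\psi'(x)>1/x$. Hence

$$\Gamma(\Sigma)\prod_j\frac{y_j^{C_j}}{\Gamma(C_j)}\le\frac{\Gamma(\Sigma)}{\Sigma^\Sigma}\prod_j\frac{C_j^{C_j}}{\Gamma(C_j)}\le h(\Sigma/N).$$

Gauss's multiplication formula gives

$$(\log h)'(x)=\sum_{r=0}^{N-1}\big[\psi(x+r/N)-\psi(x)\big]\in\Big[0,\frac{N-1}2\psi'(x)\Big],$$

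and $\psi'(x)\le1/(\sigma-1)$ for $x\ge\sigma$. Since $\Sigma/N=\sigma+N^{-1}\sum_i|k^i|$, we obtain $h(\Sigma/N)\le h(\sigma)\prod_i\beta_{k^i}$. Thus $A_1\le1$.

Now multiply (5) by $A_1A_2$. The factors $D(B)$, $y_j^{C_j}$ and $\Gamma(C_j)$ cancel. The integral over $a$ equals $\prod_i\Gamma(R_i)/\Gamma(\Sigma)$. Multiplying by the probability of $(k^1,\dots,k^N)$ and summing, we find that one trial accepts $B$ with density

$$\frac{\Gamma(\sigma)^N\prod_{ij}B_{ij}^{s-1}}{N\,h(\sigma)\,\Gamma(s)^{N^2}Z^N}\cdot\frac1{W(B)}\prod_i\sum_kc_kB_i^{\,k}
\;=\;\frac{P_N^\star(s)}{Z^N}\prod_{i,j}(NB_{ij})^{s-1}.\tag{11}$$

Here

$$P_N^\star(s)=\frac{\Gamma(Ns)^{2N}\,N^{N^2-1}}{\Gamma(N^2s)\,\Gamma(s)^{N^2}}$$

is the central density computed in [2]. Formula (11) proves part 1 of Theorem 1. It also shows that $\pi_s$ is normalizable when $Ns>1$.

## 4 Why independent columns cannot suffice

For $N=2$, independent Dirichlet columns with parameters $1/2$ and $1$ give the uniform measure [2]. In higher orders the dependence between the columns of our ensemble is unavoidable.

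**Theorem 4.** *Let $N\ge3$ and $Ns>1$. If a positive random matrix $M$ has independent columns, with arbitrary laws, then its Sinkhorn limit does not have the law $\pi_s$.*

*Proof.* We first find a divergent integral. Near the identity matrix, $\mathcal B_N$ is a cone of dimension $(N-1)^2$, parametrized by the off-diagonal entries. The function $\prod_{i\ne j}B_{ij}^{\alpha-1}$ is homogeneous on this cone, of degree $(\alpha-1)N(N-1)$. Its integral therefore diverges when $\alpha\le1/N$. Incidentally, this shows that (1) is not normalizable for $Ns\le1$.

Suppose that the limit $B$ has the law $\pi_s$. If a real matrix $T$ has zero row and column sums, then $M^T=B^T$ as monomials. Independence gives

$$\mathbb E\prod_{i,j}B_{ij}^{T_{ij}}=\prod_j\phi_j(T_{\cdot j}),\qquad \phi_j(t)=\mathbb E\prod_iM_{ij}^{t_i}\in(0,\infty].\tag{12}$$

Put $\tau=s-1/N>0$ and $t^j=\tau(N\mathbf e_j-\mathbf 1)$. For the matrix with columns $t^1,\dots,t^N$, the left side of (12) diverges by the preceding paragraph. So $\phi_j(t^j)=\infty$ for some $j$. After permuting rows and columns we may take $j=1$.

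Now let $T$ have first column $t^1$ and all other columns $-t^1/(N-1)$. It suffices to show that the left side of (12) is finite for this $T$. The numbers $s'_{ij}=s+T_{ij}$ equal $1/N$ at the $2N-2$ positions $(1,j)$ and $(i,1)$ with $i,j>1$. They exceed $1/N$ at all other positions.

Consider the trees consisting of a fixed spanning tree on the rows and columns $2,\dots,N$, the edge $(1,1)$, and one of those $2N-2$ edges. Taking their geometric mean in (7) gives $D(B)\ge B^U$, where $U_{ij}=1/(2N-2)$ at those positions. Since $N\ge3$, this value is less than $1/N$.

Combining this bound with (8) gives

$$D(B)\ge B^Q,\qquad Q_{ij}=\frac{1-\varepsilon}N+\varepsilon U_{ij}.$$

For small $\varepsilon>0$ we have $Q_{ij}<s'_{ij}$ at every position. Hence

$$\int\prod_{i,j}B_{ij}^{\,s'_{ij}-1}\,dB\le\int D(B)\prod_{i,j}B_{ij}^{\,s'_{ij}-Q_{ij}-1}\,dB<\infty .$$

The last integral is finite because (5) is a probability density and $y_j\le1$. This is the required contradiction. ∎

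## 5 Acceptance rate and the volume of the Birkhoff polytope

By (11), the acceptance probability equals $V_N(s)/Z^N$, where

$$V_N(s)=P_N^\star(s)\int\prod_{i,j}(NB_{ij})^{s-1}\,dB.$$

For $\sigma\ge4$, put $\beta=\exp\frac{N-1}{2N(\sigma-1)}$. From (3) and (4),

$$e^{\kappa/N}Z\le1+\kappa\beta^2\frac{s+1}{\sigma+1}+(e^\kappa-1-\kappa)\beta^3\frac{(s+1)(s+2)}{(\sigma+1)(\sigma+2)}+\frac{2\sqrt2\,e^\kappa}\sigma\Big(\frac\theta{\theta_s}\Big)^{\sigma/2}.\tag{13}$$

Only the last term is an estimate, and it is exponentially small. Therefore $Z^N\to e^{\kappa/s}$. Appendix A shows that $\inf_NV_N(s)>0$, so the acceptance probability is bounded below.

For $s=1$ we have $V_N(1)=P_N^\star(1)\,\nu(\mathcal B_N)$, and the constants can be made explicit.

**Corollary 5.** *For all $N\ge4$,*

$$1\ \le\ P_N^\star(1)\,\nu(\mathcal B_N)\ \le\ Z^N\ \le\ \exp\Big(\frac52+\frac{56}N+35\cdot0.88^N\Big).\tag{14}$$

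*Proof.* The middle inequality says that a probability is at most one.

For the last inequality, multiply the three non-constant terms of (13) by $N$. Here $\beta=e^{1/2N}$, and the results are at most $5+5/N^2$, $54/N$ and $35\cdot0.88^N$. Then use $\log(1+x)\le x$.

The first inequality is a direct consequence of the Robinson–Schensted–Knuth correspondence [13], and we claim no novelty for it. For a partition $\lambda$ of $Nt$, let $K_\lambda$ count the semistandard tableaux of shape $\lambda$ and content $(t,\dots,t)$. Let $d_\lambda$ count those with arbitrary entries in $\{1,\dots,N\}$. The number of non-negative integer matrices with all line sums $t$ is

$$\sum_\lambda K_\lambda^2\ \ge\ \frac{\big(\sum_\lambda K_\lambda d_\lambda\big)^2}{\sum_\lambda d_\lambda^2}=\binom{t+N-1}{N-1}^{2N}\Big/\binom{Nt+N^2-1}{N^2-1}.$$

Divide by $t^{(N-1)^2}$ and let $t\to\infty$. ∎

For $N\ge100$, (14) gives an acceptance probability of at least $e^{-3.07}>1/25$. Canfield and McKay [3] proved that

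$$\nu(\mathcal B_N)=(2\pi)^{1/2-N}N^{N-N^2}e^{N^2+1/3+o(1)}.$$

By Stirling's formula this means $V_N(1)\to e^{1/2}$. The acceptance probability thus tends to $e^{1/2-5/2}=e^{-2}$, which completes part 2 of Theorem 1.

## 6 Concluding remarks

The locally flat ensemble of [2] can be replaced by an exactly flat one at the optimal order of cost. The same method generates every Dirichlet measure on the polytope. Two modifications are enough: a few rows receive different Dirichlet parameters, and a rejection step is added. By Theorem 4, no choice of independent columns could achieve the same result for $N\ge3$.

The running time is proved in the real arithmetic model and for fixed $s$. We have not optimized its constant or tested the algorithm numerically, and the bound (14) is weak for moderate $N$. Efficient sampling when $s$ is of order $1/N$ remains open, since our estimates deteriorate as $s\to0$.

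## Appendix A

This appendix shows that a typical proposal is scaled very quickly. We then deduce the lower bound on $V_N(s)$.

**Typical proposals.** Put $\eta=N^{-1/3}$ and $\Lambda=3+1/s$, and fix $\theta'\in(\theta,\theta_s)$. Let $\mathcal E$ be the event that

$$\|M-J\|\le\eta,\qquad\|M\mathbf 1-\mathbf 1\|_\infty\le\eta,\tag{15}$$

and that $G(M_i)\ge\theta'$ and $N\|M_i\|^2\le\Lambda-1$ for all $i$. We claim that $\mathbb P(\mathcal E^c)=O(N^{-p})$ for every $p$. Each statement in the argument below holds outside an event of this size.

By (13), no row has exponent $-\frac s2\mathbf 1$, and at most $\log^2N$ rows have a non-zero exponent. We may thus write $X=X^0+X^1$. Here $X^0$ has independent gamma entries of shape $s$, while $X^1\ge0$ has at most $\log^2N$ non-zero entries. All entries of both matrices are at most $\log^2N$.

Truncate the entries of $X^0$ at this level, which changes their first two moments by less than any power of $1/N$. Hoeffding's inequality shows that all line sums of $X^0$ are $\sigma+O(N^{3/5})$, and that

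$$\sum_j(X^0_{ij})^2=Ns(s+1)+O(N^{3/5}).$$

Applied to bilinear forms on a $1/4$-net of the unit sphere, of size at most $9^N$, it also gives

$$\|X^0-s\mathbf 1\mathbf 1^\top\|=O(N^{3/5}).$$

The normalized rows of $X^0$ are Dirichlet vectors. By (3) and Markov's inequality, they all have $G\ge(\theta'+\theta_s)/2$. Finally, $M$ arises from $X/\sigma$ by multiplying its columns by factors $1+O(N^{-2/5})$. The claim follows. It holds equally when all exponents $k^i$ are set to zero.

**Convergence of the iteration.** Assume (15), with $N$ large. Let $M^{(0)}=M,M^{(1)},\dots$ be the matrices obtained by normalizing rows and columns alternately. Let $\mathbf 1+\delta_n$ be the vector of those line sums of $M^{(n)}$ that are normalized next.

Suppose that $\|\delta_n\|_\infty\le1/2$ and $\|M^{(n)}-J\|\le1$. Define $z$ entrywise by $z=1/(1+\delta_n)-1$, so that $|z|\le2|\delta_n|$. Up to transposition, $\delta_{n+1}=M^{(n)\top}z$. This vector has zero sum, so it also equals $(I-J)(M^{(n)}-J)^\top z$. Consequently

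$$\|\delta_{n+1}\|_\infty\le2\|\delta_n\|_\infty,\qquad\|\delta_{n+1}\|\le2\|M^{(n)}-J\|\,\|\delta_n\|,\qquad\|M^{(n+1)}-M^{(n)}\|\le4\|\delta_n\|_\infty .$$

Also $\delta_0=(M-J)\mathbf 1$, so $\|\delta_0\|\le\sqrt N\|M-J\|$. As long as $\|M^{(n)}-J\|\le20\eta$, we obtain

$$\|\delta_n\|\le(40\eta)^{n-1}\,2\sqrt N\,\|M-J\|^2\qquad(n\ge1),\tag{16}$$

and hence

$$\sum_n\|\delta_n\|_\infty\le\eta+2\eta+160N^{-1/2}\le4\eta .$$

This gives $\|M^{(n+1)}-J\|\le17\eta$, so the bounds hold for all $n$ by induction. In particular,

$$B_{ij}/M_{ij}=1+O(\eta)\quad\text{uniformly in }i,j.\tag{17}$$

**The lower bound on $V_N(s)$.** Take all $s_{ij}=s$. Lemma 2 and $D\le1$ give

$$\mathbb E\prod_j(Ny_j)^\sigma=P_N^\star(s)\int D(B)\prod_{i,j}(NB_{ij})^{s-1}\,dB\le V_N(s).\tag{18}$$

For a square matrix of independent, identically distributed, centered entries with finite fourth moment, the operator norm divided by $\sqrt N$ converges in probability to twice the standard deviation [14]. We have

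$$M-J=(I-J)(X-s\mathbf 1\mathbf 1^\top)\,\mathrm{diag}(X^\top\mathbf 1)^{-1}.$$

Thus, with probability tending to one, (15) holds and $\|M-J\|=O(N^{-1/2})$.

On this event $y_j$ is proportional to $e^{v_j}$, where $v=-\sum_{n\text{ odd}}\log(1+\delta_n)$. By (16), $\|v\|=O(N^{-1/2})$. Subtract the mean from $v$, which does not increase its norm. Then

$$-\sum_j\log(Ny_j)=N\log\Big(\frac1N\sum_je^{v_j}\Big)\le\|v\|^2=O(1/N).$$

So the left side of (18) is bounded below for large $N$. It is positive for each remaining $N$, and therefore $\inf_NV_N(s)>0$.

## Appendix B

Here we compute $B$ to any required accuracy, with a certified error. The certificate is a maximum principle related to the stability arguments in [9].

Let $A$ be a stochastic diagonal rescaling of $M$, with row sums $r$, and suppose that

$$\xi:=\frac{\|r-\mathbf 1\|_\infty}{\min_{ij}A_{ij}}<1.$$

Write $B_{ij}=u_iA_{ij}/(A^\top u)_j$, with $\max u=1$ and $\min u=1-d$. Then $(A^\top u)_j\le1-d\min A$. The row of $B$ with $u_i=1$ sums to one, which forces $r_i\le1-d\min A$. Hence $d\le\xi$, and

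$$1-\xi\le B_{ij}/A_{ij}\le(1-\xi)^{-1}.\tag{19}$$

To see when this certificate succeeds, put $m=\min_{ij}M_{ij}$. Write $A_{ij}=u'_iM_{ij}/(M^\top u')_j$ with $\max u'=1$, so that $m\le(M^\top u')_j\le1$. If all $r_i\ge1/2$, then $1/2\le u'_iN/m$. Thus

$$\min_{ij}A_{ij}\ge m^2/2N.\tag{20}$$

The same bound holds for $A=B$.

Set $\ell=1+\log(1/m)/\log N$. Each $M_{ij}$ is a beta variable. Its first parameter is bounded away from zero, and the sum of its parameters is $O(N)$. Hence $\mathbb E M_{ij}^{-c}=O(N^c)$ for some $c>0$. A union bound shows that every moment of $\ell$ is bounded uniformly in $N$.

We use the following theorem of Linial, Samorodnitsky and Wigderson [15]. A positive matrix can be rescaled to have all line sums within $\varepsilon$ of one, in a number of arithmetic operations polynomial in $N$ and $\log(1/\varepsilon)$.

Run that algorithm and the Sinkhorn iteration in parallel. Stop when (19) certifies, for one of them, a matrix $\widehat B$ with

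$$|\log(\widehat B_{ij}/B_{ij})|\le N^{-n}\quad\text{for all }i,j.\tag{21}$$

We call this the *approximation of level $n$*. By (20), it suffices to reach line-sum errors $N^{-O(n+\ell)}$. On $\mathcal E$ and for large $N$, (16) shows that this takes $O(n+\ell)$ Sinkhorn steps, each of cost $O(N^2)$. In every case the cost is polynomial in $N$, $n$ and $\ell$.

Thus there are constants $C$ and $p\ge1$ such that level $n$ costs at most

$$N^2\,\Xi\,n^p,\qquad\Xi=C\ell^p\big(1+N^p\,\mathbb 1_{\mathcal E^c}\big).\tag{22}$$

By Appendix A, every moment of $\Xi$ is bounded uniformly in $N$.

## Appendix C

We now prove part 3 of Theorem 1. The devices of refining a comparison only when necessary [11] and of Poisson thinning [16] are standard.

**Exact comparisons.** Suppose that a number $x\in[0,1]$ can be computed from the level-$n$ approximation in $O(N^2)$ operations, with a known error bound $O(N^{c-n})$ for a constant $c$. Draw a uniform variable, and increase $n$ until it lies outside the error interval. This realizes an event of probability exactly $x$. Given $M$, level $n+1$ is needed with probability $O(N^{c-n})$. By (22), the conditional expected cost is $O(N^2\Xi)$.

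This applies to $A_1$. Indeed $a_i\propto M_{i1}/B_{i1}$ and $y=B^\top a$, so (21) determines $\log A_1$ within $O(N^{2-n})$. It determines $\log W(B)$ to the same accuracy.

**The determinant.** Use level one to try to certify that

$$\sigma\ge4,\qquad G(B_i)\ge\theta,\qquad N\|B_i\|^2\le\Lambda\quad\text{for all }i.\tag{23}$$

By (17), this succeeds on $\mathcal E$ for large $N$.

If it fails, evaluate the polynomial (7) at $\widehat B$ as a Laplacian minor, in $O(N^3)$ operations. This polynomial has positive coefficients and degree $2N-1$, so the result determines $\log D(B)$ within $O(N^{1-n})$. We can then make an exact comparison with $A_2$. The extra factor $N$ in the cost is absorbed by $\Xi$.

If (23) holds, we avoid computing the determinant. Put

$$\rho=1-\theta^2,\qquad f_i=B_i-\mathbf 1/N,\qquad H=\sum_if_if_i^\top=(B-J)^\top(B-J),$$

viewing the $f_i$ as column vectors. Lemma 3 gives $0\preceq H\preceq\rho I$. Moreover,

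$$\kappa_0=\sum_{r\ge0}\frac{\rho^r}{r+1},\qquad-\log D=\sum_{r\ge0}\frac{\operatorname{tr}H^{r+1}}{r+1}.$$

Factorize

$$A_2=\frac{e^{\kappa_0\operatorname{tr}H}}{W(B)}\cdot\frac{e^{-\kappa_0\operatorname{tr}H}}{D(B)} .$$

The first factor is at most one, because $w(b)\ge e^{\kappa(\|b\|^2-1/N)}$ and $\operatorname{tr}H=\sum_i\|B_i\|^2-1$. It is handled by an exact comparison. The second factor is realized as follows.

> **Algorithm 2 (determinant test)**
>
> 1) Draw a Poisson number of independent tests, with mean $\Lambda\kappa_0$.
>
> 2) In each test, choose a row $i$ uniformly and an integer $r\ge0$ with probability $\rho^r/((r+1)\kappa_0)$. Let the test fail with probability
> $$\frac N\Lambda\,f_i^\top\big(I-(H/\rho)^r\big)f_i\ \in[0,1].$$
>
> 3) Accept if no test fails.

Averaged over $i$ and $r$, a test fails with probability $(\kappa_0\operatorname{tr}H+\log D)/(\Lambda\kappa_0)$. The number of failures is therefore Poisson with mean $\kappa_0\operatorname{tr}H+\log D$. So Algorithm 2 accepts with probability exactly $e^{-\kappa_0\operatorname{tr}H}/D$.

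A test needs $O(r+1)$ matrix–vector products. Entrywise relative accuracy $\varepsilon/(r+1)$ in $\widehat B$ gives error $O(\varepsilon/(r+1))$ in the operator norm of $H$, since $\|B\|=1$. This gives error $O(N\varepsilon)$ in the failure probability. Exact comparison thus costs $O(N^2\Xi)$ times a polynomial in $r$. The variable $r$ has geometric tails, and the expected number of tests is bounded. Hence the whole test has conditional expected cost $O(N^2\Xi)$.

**Writing down the result.** The accepted limit $B$ has the law $\pi_s$, but so far we know it only through approximations. Draw an independent uniform shift $\zeta\in[0,1]^{(N-1)^2}$. In the free coordinates, consider the nested grids of cubes of side $N^{-n}$, $n\ge1$, shifted by $\zeta$.

Call a cube *small* if every matrix entry is positive on it and varies over it by a factor of at most $1+N^{-2}$. This can be checked in $O(N^2)$ operations, because every entry takes its extreme values at the lowest and highest corners. The maximal small cubes partition the interior of $\mathcal B_N$. By (20), the one containing $B$ has level $O(\ell)$.

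Find this cube by examining the levels in order. Because of the random shift, the approximation of level $n'$ fails to identify the cube of level $n$ with conditional probability $O(N^{2+n-n'})$. The search therefore has conditional expected cost $O(N^2\Xi\ell^{p+1})$.

Finally, output a fresh sample from $\pi_s$ conditioned on this cube. The density (1) varies over a small cube by a factor of at most $e^{|s-1|}$. So rejection from the uniform law on the cube takes $O(N^2)$ expected operations, using as an upper bound the product of the entrywise maxima of $B_{ij}^{s-1}$. Resampling within a cell of a partition preserves $\pi_s$, so the output has exactly this law.

By the moment bounds on $\ell$ and $\Xi$, each trial has expected cost $O(N^2)$, even if it is charged for this last stage. The trials are independent and identically distributed, and their expected number is bounded by part 2 of Theorem 1. Wald's identity completes the proof. ∎
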